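\documentclass[11pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,parskip}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\com}{com}
\DeclareMathOperator{\open}{open}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\fmin}{f_{\min}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}

\title{The Online Connected Submodular Cover Problem:\\
Optimal Exponents for Online Group and Directed Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gupta and Levin showed that a submodular cover can be maintained online with
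the competitive ratio of online set cover, a product of two logarithms. We
study the problem when the cover must also be connected to a root in an
$n$-vertex network. This includes the online group Steiner tree and directed
Steiner tree problems, for which the best lower bound was the
$\tilde\Omega(\ln^2 n)$ inherited from set cover.

We determine the exponent of the optimal randomized competitive ratio. For
polynomially bounded inputs, the ratio is $(\ln n)^{3\pm o(1)}$ in undirected
graphs with edge costs, and $(\ln n)^{4\pm o(1)}$ with vertex costs or directed
arcs. The lower bounds are unconditional and hold already for group and
directed Steiner tree. They are built from two-server private information
retrieval. The algorithms handle arbitrary monotone submodular functions and
run in quasi-polynomial time.
\end{abstract}

\section{Introduction}

In online submodular cover, monotone submodular functions on a ground set $N$
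of $n$ elements arrive one at a time. An algorithm buys elements irrevocably so
that each function attains its maximum. Gupta and Levin~\cite{GL} gave an
$O(\ln n\ln(T\kappa))$-competitive algorithm for $T$ requests, where $\kappa$
bounds the ratio of $f(N)$ to the smallest nonzero marginal $\fmin$. For
polynomially bounded parameters this is $O(\ln^2 n)$, which is essentially
optimal even for set cover~\cite{Kor,Lev}.

Their motivating applications place servers or sensors in a network, where one
must often pay to connect them too. We ask how much harder this makes the
problem. \emph{Online connected submodular cover} is defined as follows.

\begin{quote}
A graph on the vertex set $N$ is given, with nonnegative costs and a root $r$
from which all vertices are reachable. Monotone submodular functions
$f^{(1)},\dots,f^{(T)}$ on $N$ arrive online. After $f^{(t)}$ arrives, the set
$S_t$ of vertices reachable from $r$ in the purchased subgraph must satisfy
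$f^{(t)}(S_t)=f^{(t)}(N)$. Purchases are permanent. The benchmark $\opt$ is the
least cost of a subgraph satisfying all $T$ requests.
\end{quote}

If each request asks for at least one vertex of a given group, then $\kappa=1$
and we obtain \emph{online group Steiner tree}. Singleton groups in a directed
graph give \emph{online directed Steiner tree}. For polynomially many groups,
Alon, Awerbuch, Azar, Buchbinder and Naor~\cite{AAABN} obtained ratios
$O(\ln^3n)$ on trees and $O(\ln^4n)$ on undirected graphs twenty years ago. To
our knowledge these bounds have not been improved, and none of these problems
was known to be harder online than set cover. We find the correct exponents.

\begin{theorem}[Main Theorem]\label{thm:main}
On inputs with $T\kappa\le n^{O(1)}$, the optimal randomized competitive ratio
for online connected submodular cover is
\begin{enumerate}
\item $(\ln n)^{3\pm o(1)}$ in undirected graphs with edge costs;
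\item $(\ln n)^{4\pm o(1)}$ in undirected graphs with vertex costs, and in
directed graphs.
\end{enumerate}
The same holds for group Steiner tree in each model, and for directed Steiner
tree.
\end{theorem}

Thus connectivity costs one additional logarithm in the first model and two in
the others. The theorem follows from the next two.

\begin{theorem}\label{thm:upper}
Online connected submodular cover has a randomized algorithm with competitive
ratio
\begin{align*}
&O\big(\ln^3 n\cdot\ln(nT\kappa)\cdot(\ln\ln n)^3\big)
 &&\text{for directed arcs or vertex costs,}\\
&O\big(\ln^2 n\cdot\ln(nT\kappa)\cdot(\ln\ln n)^4\big)
 &&\text{for undirected edge costs.}
\end{align*}
Its expected number of arithmetic operations and value queries is
$n^{O(\ln n)}$ times a polynomial in $T$, $\ln\kappa$ and the bit length of the
costs.
\end{theorem}

\begin{theorem}\label{thm:lower}
Every randomized online algorithm, whatever its running time, has competitive
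ratio at least $(\ln n)^{3-o(1)}$ for group Steiner tree on trees. It has ratio
at least $(\ln n)^{4-o(1)}$ for undirected group Steiner tree with vertex
costs, and for directed Steiner tree. The adversary is oblivious and makes at
most $n$ requests.
\end{theorem}

In particular, the tree algorithm of~\cite{AAABN} is almost optimal, while the
logarithm it loses in passing to general graphs is unnecessary. We leave open
the lower-order factors, and whether the undirected bound can be attained in
polynomial time.

\subsection{Our Techniques.}

\paragraph{The algorithm.}
The standard approach flattens the optimum into a tree of height $h=O(\ln n)$,
solves a linear program online, and rounds it. Flattening loses a factor $h$,
because each level pays for its own approximation of the optimum. We instead
use a recursive description in which a split only promises a connection, and
almost all the cost is paid at the bottom.

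Online, this creates a difficulty. A change near the top forces us to buy
everything below it again, and small changes on $h$ levels accumulate. We
therefore watch conditional probabilities across \emph{dyadic blocks} of
levels, so that only $O(\ln h)$ errors can accumulate. A concave potential
bounds all repurchases by the entropy of the description, up to factors of
$\ln h$ (Section~\ref{sec:alg}). This entropy is $O(\ln^2n)$ in general. In
undirected graphs it drops to $\tilde O(\ln n)$, since split points need only
be named approximately (Section~\ref{sec:undir}).

\paragraph{The lower bounds.}
Group Steiner tree has an integrality gap of about $\ln^2n$~\cite{HKKSW}. This
does not by itself hinder an algorithm with unlimited time, which can buy an
optimal solution for the requests seen so far. We need many successive batches
of requests that one hidden solution satisfies, although each batch defeats the
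solutions bought earlier.

Our hidden solution encodes a long message. Each batch reveals one symbol
through constraints on pairs of siblings in a tree. Since the tree must have
nearly logarithmic height, each level can use only $(\ln n)^{o(1)}$ bits, while
the message has about $\ln^4n$ symbols. Private information retrieval provides
codes with these parameters. The algorithm must then keep paying until it holds
about $\ln^2n$ times the optimum (Section~\ref{sec:tree}).

Next we make its purchases useless and repeat. On a tree, this can be done
about $\ln n$ times by gradually revealing which of many copies contains the
optimum. With vertex costs it can be done about $\ln^2n$ times
(Section~\ref{sec:dir}). There the optimum makes about $\ln n$ choices of
$\ln n$ bits each. A vertex cannot record them all, but it can record a short
digest of each, computed with the same code. Once a choice is refuted, all
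purchases made below it serve only a tiny fraction of the new requests.

\subsection{Related Work}

\paragraph{Connected Covering.}
The offline problem is the polymatroid Steiner tree problem~\cite{CZ}. Our
rounding descends from that of Garg, Konjevod and Ravi~\cite{GKR}, and its
analysis resembles that of recursive greedy algorithms~\cite{CP}. Recursive
decompositions that avoid the flattening loss offline are due to Grandoni,
Laekhanukit and Li~\cite{GLL} and Ghuge and Nagarajan~\cite{GN}. Telescoping
ball volumes is familiar from tree embeddings~\cite{FRT}. Our random groups are
those of Halperin and Krauthgamer~\cite{HK}, who proved a conditional
$\ln^{2-\varepsilon}n$ hardness of approximation. We replace their label cover
instance by a code, and need an analysis that separates old purchases from new
ones.

\paragraph{Online Covering and Network Design.}
Polylogarithmic ratios in quasi-polynomial time were known for group Steiner
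tree with vertex costs~\cite{NPS} and for directed Steiner tree~\cite{CEKP}.
Conditional entropies on a tree appear as a potential in the work of Coester
and Lee~\cite{CL}. Composing an inner instance with an outer guessing game goes
back to Feige and Korman~\cite{Kor}. Levin~\cite{Lev} used this framework for
an unconditional, almost tight lower bound for randomized online set cover; see
also Doron-Arad and Naor~\cite{DN}. For directed connectivity between arbitrary
pairs, superpolylogarithmic lower bounds are known~\cite{HLMT}.

\paragraph{Private Information Retrieval.}
Our code is a form of the two-server scheme of Dvir and Gopi~\cite{DG}, with a
decoding identity like those in~\cite{LVW,GKS}. It uses matching vectors in the
style of~\cite{FW,Gro}. We claim no novelty for the code, and include a proof
in Appendix~\ref{app:code}. The digests of Section~\ref{sec:dir} are close in
spirit to conditional disclosure of secrets~\cite{LVW}.

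\subsection{Notation and Preliminaries.}

Write $f(A\mid S)=f(A\cup S)-f(S)$. A set $S$ \emph{covers} $f$ if $f(S)=f(N)$;
otherwise $f(N\mid S)\ge\fmin$. We assume that $n\ge3$, that the graph is
simple, and that $\kappa$ is known. Vertex costs reduce to directed arcs by
charging each arc the cost of its head. We use projected gradient ascent in the
following form.

\begin{theorem}[Zinkevich~\cite{Zin}]\label{thm:ogd}
Let $K$ be compact and convex with diameter $D$, and let $G_1,\dots,G_J$ be
concave on $K$ with supergradients of norm at most $C$. Projected gradient
ascent chooses each $y_j\in K$ using only $G_1,\dots,G_{j-1}$, and guarantees
$\frac1J\sum_j\big(G_j(x)-G_j(y_j)\big)\le O(CD/\sqrt J)$ for all $x\in K$.
\end{theorem}

\section{An $\tilde O(\ln^3 n\,\ln(nT\kappa))$ competitive algorithm}
\label{sec:alg}

Fix a guess $\beta$ for $\opt$; we remove it in Section~\ref{sec:analysis}.
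Delete arcs costing more than $\beta$, and replace each remaining cost $c$ by
$\lfloor cn/\beta\rfloor+1$. Call a tree rooted at $r$ \emph{cheap} if its new
cost is at most $2n$. Every such tree of original cost at most $\beta$ is
cheap.

\subsection{Describing Solutions Recursively.}

Consider a rooted tree in which the children of each internal node are
partitioned into nonempty \emph{slots}. A \emph{completion} of a node $v$ is
obtained by starting at $v$ and recursively choosing one child from every slot.

\begin{definition}[Blueprint]
A \emph{blueprint} of height $h$ and entropy $H\ge1$ is such a tree $\cB$, with
all leaves at depth $h$. Each node $v$ has a budget $b_v\ge0$, a source vertex
$s_v$, and a set of arcs. Each leaf \emph{delivers} a vertex $d_v$ and has a
length $\ell_v\in[0,nH]$. The root has source $r$ and budget $M=\Theta(n)$. We
require:
\begin{itemize}
\item[(B1)] Nodes in one slot have a common budget, and the budgets of the
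slots of $v$ sum to $b_v$.
\item[(B2)] The arcs of any completion $Q$ of $v$ cost $O(b_v)$. They connect
$s_v$ to every vertex that $Q$ delivers, and to the source of every child of a
node of $Q$.
\item[(B3)] $\sum_{\text{leaves }v}e^{-\ell_v}\le1$. For every cheap tree,
some completion $Q$ of the root delivers all its vertices other than $r$ and
satisfies $\sum_{\text{leaves }v\in Q}b_v\ell_v\le HM$.
\end{itemize}
\end{definition}

In our constructions, nodes with an empty slot are deleted from the bottom up.

\begin{lemma}\label{lem:dirblue}
Every directed graph has a blueprint of size $n^{O(\ln n)}$, height $O(\ln n)$
and entropy $O(\ln^2n)$.
\end{lemma}

\begin{proof}
Let $M=2n$ and $h=\lceil\log_{3/2}n\rceil+1$. Each slot carries a task
$(s,P,b)$: connect $s$ to the vertex set $P$ within the integer budget $b$. Its
nodes have source $s$ and budget $b$. The root has one slot, with task
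$(r,\emptyset,M)$.

At depths less than $h$, a slot has a node for each choice of a vertex $w$, a
partition $P=P_0\sqcup P_1$, and a split $b=b_0+b_1$. This node has no arcs,
and has two slots with tasks $(s,P_0\cup\{w\},b_0)$ and $(w,P_1,b_1)$. At depth
$h$, a slot has a leaf for each vertex $d$ such that $P\subseteq\{s,d\}$ and
either $d=s$ or $(s,d)$ is an arc of cost at most $b$. The leaf holds this arc,
if any, and delivers $d$. Property (B1) is clear. By induction every completion
performs its task, and (B2) follows.

Since $|P|\le h$, slots have polynomial size. Set $H$ and every $\ell_v$ to the
logarithm of the number of leaves, or to $1$ if that is larger. An arborescence
with at least two arcs splits into two arc-disjoint arborescences, each with at
most two thirds of the arcs, where the second is rooted at a vertex of the
first. Split a cheap tree recursively in this way, splitting off an empty piece
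when at most one arc remains. This gives the completion in (B3).
\end{proof}

\subsection{An LP for Connected Submodular Cover.}

Fix a blueprint. Let $\bar x_v$ be the probability that $v$ lies in a
completion of the root that chooses uniformly in each slot. Let $K_0$ be the
set of vectors $x$, indexed by nodes, with
\[
x_{\rm root}=1,\qquad
\sum_{u\in\sigma}x_u=x_v\ \text{ for each slot $\sigma$ of $v$},\qquad
x\ge\frac{\bar x}{n},\qquad
\sum_{\text{leaves }v}b_v\ell_vx_v\le2HM.
\]
For any node $w$ and any depth $i\ge\dep(w)$, property (B1) gives
\begin{equation}\label{eq:mass}
\sum_{v\text{ below }w,\ \dep(v)=i}b_vx_v=b_wx_w .
\end{equation}

The covering constraints extend Wolsey's inequalities~\cite{Wol} to trees. Take
any vertex set $S\ni r$, and any vertex sets $(R_v)_{v\in\cB}$ with
$R_v=\{d_v\}$ at the leaves. Let $R_{<v}$ be the union of the sets at the
proper ancestors of $v$. The constraint is
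\begin{equation}\label{eq:cover}
2\sum_{v\in\cB}x_v\,f(R_v\mid S\cup R_{<v})\ \ge\ f(N\mid S).
\end{equation}
Let $K_t$ consist of the points of $K_{t-1}$ that satisfy all these constraints
for $f=f^{(t)}$.

\begin{lemma}\label{lem:relax}
If $\opt\le\beta$, then every $K_t$ is nonempty.
\end{lemma}

\begin{proof}
Apply (B3) to an optimal tree to get $Q$, and put
$x=(1-1/n)\chi_Q+\bar x/n$. Then $x\in K_0$ and $2x\ge\chi_Q$. The set
$S\cup\bigcup_{v\in Q}R_v$ covers $f$. Adding the sets $R_v$ from the top down,
submodularity gives $f(N\mid S)\le\sum_{v\in Q}f(R_v\mid S\cup R_{<v})$.
\end{proof}

\subsection{Maintaining a Stable Fractional Solution.}

Let $\lambda=\lfloor\log_2h\rfloor+1$. If $v$ has depth $i\ge1$, its
\emph{anchor} $\alpha(v)$ is its ancestor at depth $i^-$, the number obtained
by clearing the lowest nonzero bit of $i$. Put $p_v(x)=x_v/x_{\alpha(v)}$.
Following anchors reaches the root in at most $\lambda$ steps, so $x_v$ is a
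product of at most $\lambda$ of these ratios.

We choose points $x^t\in K_t$, starting with any $x^0\in K_0$. Each nonroot
node keeps a reference value $\hat p_v$, initially $p_v(x^0)$. The node
\emph{fires} at time $t$ if $|\ln(p_v(x^t)/\hat p_v)|>1/\lambda$. It then
resets $\hat p_v$ to $p_v(x^t)$, and we are \emph{charged} $b_vx^t_v$.

\begin{lemma}\label{lem:frac}
As long as $K_t\neq\emptyset$, random points $x^t\in K_t$ can be chosen online
with expected total charge $O\big((\lambda^3H+h)M\big)$.
\end{lemma}

\begin{proof}
Define the nonnegative potential
\[
U(x;\hat p)=\sum_{v\neq\rm root}b_vx_v\left[4\lambda^2\ln\frac1{p_v(x)}
 +\min\Big\{1,\ \lambda^2\ln^2\frac{p_v(x)}{\hat p_v}\Big\}\right].
\]

\emph{$U$ is concave in $x$.} The term for $v$ is
$b_vx_{\alpha(v)}\,\varphi(x_v/x_{\alpha(v)})$, where
$\varphi(p)=p\,[-4\lambda^2\ln p+\min\{1,\lambda^2u^2\}]$ and
$u=\ln(p/\hat p_v)$. We have $p\varphi''(p)=\lambda^2(2u-2)\le0$ for
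$|u|<1/\lambda$, and $p\varphi''(p)=-4\lambda^2$ for $|u|>1/\lambda$. At the
two junctions $\varphi$ is a minimum of smooth functions, so its slope drops.
Hence $\varphi$ is concave, and so is its perspective.

\emph{$U$ is small on $K_0$.} Let $e_i=\sum_{\dep(v)=i}b_vx_v\ln(1/x_v)$. By
\eqref{eq:mass}, $0=e_0\le\dots\le e_h$ and
$\sum_{\dep(v)=i}b_vx_v\ln(1/p_v(x))=e_i-e_{i^-}$. The intervals $(i^-,i]$ of
any one length are disjoint, so these differences sum to at most $\lambda e_h$.
The inequality $x\ln(1/x)\le x\ell+e^{-\ell}$, together with (B3), gives
$e_h\le(2H+1)M$. The terms with a minimum contribute at most $hM$. Thus
$U=O((\lambda^3H+h)M)$.

\emph{Choosing $x^t$.} Let $V_t=\max_{x\in K_t}\E\,U(x;\hat p)$, where $\hat p$
is the random reference vector after time $t$. For $y\in K_{t-1}$ define the
concave function
\[
G_y(x)=\E\big[\text{charge at time $t$}+U(x;\text{new references})\big],
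\]
where we set $x^t=y$ and average over the earlier random choices. At $x=y$,
firing a node lowers its minimum from $1$ to $0$, which pays its charge
exactly. Hence $G_y(y)\le V_{t-1}$.

Apply Theorem~\ref{thm:ogd} on $K_t$ with $G_j=G_{y_j}$. The supergradients are
bounded because $x\ge\bar x/n$. For $J$ large enough,
\[
\frac1J\sum_jG_{y_j}(x)\le V_{t-1}+M/t^2\qquad\text{for all }x\in K_t .
\]
The list $y_1,\dots,y_J$ depends only on the requests. Draw $x^t$ uniformly
from it, independently of the past. Then
$\E[\text{charge at time }t]+V_t\le V_{t-1}+M/t^2$, and summing over $t$ proves
the lemma.
\end{proof}

\subsection{Rounding Fractional Solutions.}

Fix the sequence $x^0,x^1,\dots$. A \emph{run} maintains a tree of \emph{live
copies} of nodes. To \emph{grow} a copy of $v$ at time $t$, sample a completion
of $v$, choosing the child $u$ in each slot of $w$ with probability
$x^t_u/x^t_w$, independently across slots. Buy its arcs and make its nodes live
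copies.

At time $0$, grow one copy of the root. Let $\tau_v$ be the last time that $v$
or an ancestor fired, or $0$ if there is none, and put $z_v=x_v^{\tau_v}$. At
time $t$, do the following for each firing node $v$ with no firing proper
ancestor. Retire all live copies of $v$ and their descendants. Then, below each
live copy of its parent $w$, grow an independent
$\mathrm{Poisson}(x^t_v/z_w)$ number of copies of $v$.

By induction the expected number of live copies of $v$ is always $z_v$. By
(B2), a run therefore costs $O(M+\text{total charge})$ in expectation, and
every vertex delivered by a live leaf is connected to $r$.

At a fixed time, the live copies form a branching process. The offspring of a
copy of $w$ consist of independent \emph{parts} of two kinds. Each slot
contributes at most one copy, which is of $u$ with probability $z_u/z_w$ for
each of its nodes $u$ with $\tau_u=\tau_w$. Each child $u$ with
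$\tau_u>\tau_w$ contributes $\mathrm{Poisson}(z_u/z_w)$ copies.

\begin{lemma}[Rounding Lemma]\label{lem:round}
Fix $t$, $f$ and $S$. Independently for each node $v$, let $R_v$ be distributed
as the set delivered by the live leaves below one copy of $v$. Then the
expected left side of \eqref{eq:cover} at $x^t$ is at most
$15(h+1)\,\E f(R_{\rm root}\mid S)$.
\end{lemma}

\begin{proof}
None of $v,\alpha(v),\alpha(\alpha(v)),\dots$ has fired since time $\tau_v$.
For each of them, the ratios at times $\tau_v$ and $t$ are within a factor
$e^{1/\lambda}$ of the same reference. Hence $x_v^t\le e^2z_v$, and so
$2x^t_v\le15z_v$.

We claim that for every monotone submodular $g$ with $g(\emptyset)=0$,
\begin{equation}\label{eq:level}
\sum_{u\text{ child of }w}z_u\E\,g(R_u\mid R_w)\ \le\ z_w\E\,g(R_w).
\end{equation}
Add the independent parts of $R_w$ one at a time. By submodularity, it suffices
to show for every such $g$ that the set $X$ delivered by one part satisfies
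$\E g(X)\ge\sum_u(z_u/z_w)\E g(R_u\mid X)$, summing over the children in that
part. For a slot this holds because $\E g(X)=\sum_u(z_u/z_w)\E g(R_u)$. For a
Poisson part with count $Z$ and mean $\mu$, let $m_i$ be the expected marginal
value of a fresh copy after $i$ copies. These numbers are nonincreasing, so
\[
\E g(X)=\E\sum_{i<Z}m_i\ \ge\ \sum_{i\ge1}\Pr[Z=i]\,i\,m_{i-1}=\mu\E\,m_Z .
\]
This proves \eqref{eq:level}.

Apply \eqref{eq:level} with $g=f(\cdot\mid S\cup R_{<w})$. It shows that
$\sum_{\dep(v)=i}z_v\E f(R_v\mid S\cup R_{<v})$ is nonincreasing in $i$. At
$i=0$ it equals $\E f(R_{\rm root}\mid S)$. Now sum over the $h+1$ depths.
\end{proof}

\subsection{The Analysis.}\label{sec:analysis}

Fix also a guess $\Gamma\ge n^2t^2\kappa$. The algorithm chooses $x^t$ by
Lemma~\ref{lem:frac} and maintains $m=\lceil60(h+1)\ln\Gamma\rceil$ runs, which
are independent given the points $x^t$. If request $t$ remains unsatisfied, it
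buys all arcs of original cost at most $\beta$.

\begin{lemma}\label{lem:ratio}
Blueprints of height $h$ and entropy $H$ give competitive ratio
$O\big(h(\lambda^3H+h)\ln(nT\kappa)\big)$.
\end{lemma}

\begin{proof}
In original costs, the runs cost $O(m(\lambda^3H+h)\beta)$ in expectation. Let
$f=f^{(t)}$, and let $S$ consist of $r$ and the vertices delivered by the first
$j$ runs. By \eqref{eq:cover} and Lemma~\ref{lem:round}, the next run gains at
least $f(N\mid S)/(15(h+1))$ in expectation. After $m$ runs the expected
deficit is at most $f(N)/\Gamma$. So the request is unsatisfied with
probability at most $\kappa/\Gamma\le1/(n^2t^2)$. The fallback costs at most
$n^2\beta$, and thus contributes $O(\beta)$ in total.

It remains to remove the guesses. Buy all free arcs. When they first fail to
suffice, start with $\beta$ equal to the least positive cost and $\Gamma=n^2$.
Double $\beta$ if $K_t$ becomes empty or the arcs of cost at most $\beta$
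cannot satisfy the request. Square $\Gamma$ if it is too small. In either case,
restart from the current request. Lemma~\ref{lem:relax} gives $\beta\le2\opt$
throughout. Each restart doubles $\beta\ln\Gamma$, so the cost bounds form a
geometric series.
\end{proof}

With Lemma~\ref{lem:dirblue}, this gives the first ratio in
Theorem~\ref{thm:upper}.

\section{An $\tilde O(\ln^2 n\,\ln(nT\kappa))$ competitive algorithm for
undirected graphs}\label{sec:undir}

The second ratio follows from Lemma~\ref{lem:ratio} and a better blueprint.
Subdivide the rounded edges into unit edges, obtaining $n'=O(n^3)$ vertices.
The functions $f^{(t)}$ ignore the new vertices, and we buy an original edge
once all its pieces have been chosen. Write $B(u,\rho)$ for a closed ball in
the resulting metric $d$.

\begin{lemma}
The subdivided graph has a blueprint of size $n^{O(\ln n)}$, height $O(\ln n)$
and entropy $O(\ln n\ln\ln n)$.
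\end{lemma}

\begin{proof}
Let $k=\lceil\log_24n\rceil\ge4$ and $M=2^k$. For $0\le i\le k$ put
$M_i=2^{k-i}$ and $\rho_i=M_i/k$. Build a net $N_i$ by scanning the vertices in
decreasing order of $|B(u,\rho_i)|$, and keeping those whose ball is disjoint
from all balls kept so far. Each vertex $u$ then has a representative
$[u]_i\in N_i$ with
\[
d(u,[u]_i)\le2\rho_i,\qquad |B([u]_i,\rho_i)|\ge|B(u,\rho_i)|.
\]
Since $\rho_k<1$, we may take $[u]_k=u$.

\emph{Construction.} A task of level $i$ is a pair $(s,t)\in N_i^2$ with
$d(s,t)\le2M_i$. The nodes of its slot have source $s$ and budget $M_i$. For
$i<k$ they are the triples $(u_0,u_1,u_2)$ such that $(u_0,u_1)$ and
$(u_1,u_2)$ are tasks of level $i+1$ and $d(s,u_0),d(t,u_2)\le3\rho_i$. Such a
node has these two tasks as its slots, and holds shortest paths from $s$ to
$u_0$ and from $u_2$ to $t$. For $i=k$ the slot has one leaf, which holds a
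shortest $s$--$t$ path and delivers $s$.

The root has one slot, with a \emph{top node} for each $u\in N_0\cap B(r,2M)$.
This node has source $r$ and budget $M$, holds a shortest $r$--$u$ path, and
has the single task $(u,u)$ of level $0$.

A completion of a node of level $i$ is connected and contains $s$ and $t$. Each
nonleaf level contributes cost at most $6M_i/k$, and the leaves at most $2M_i$.
The total is at most $8M_i$, so (B1) and (B2) hold.

\emph{Lengths.} For a leaf $v$ delivering $p$, define
\[
\ell_v=k\ln2+2\ln n'+\sum_{i<k}\sum_{u}
 \ln\frac{|B(p,9M_i)|}{|B(u,\rho_{i+1})|},
\]
where $u$ ranges over the three entries of the level-$i$ triple above $v$. Each
such $u$ is within distance $8M_i$ of $p$. So the balls $B(u,\rho_{i+1})$
around its possible values are disjoint subsets of $B(p,9M_i)$. A leaf is
determined by its $k$ choices of slot, its top node, and its triples. Summing
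over these and over $p$ gives $\sum_ve^{-\ell_v}\le1$. Also
$0\le\ell_v=O(\ln^2n)$.

\emph{A short completion.} Double the edges of a cheap tree and add stationary
steps to get a closed walk $w$ indexed by $\mathbb Z_M$. Choose
$\theta\in\mathbb Z_M$ uniformly. The tasks
\[
\big([w(\theta+jM_i)]_i,\ [w(\theta+(j+1)M_i)]_i\big),
\qquad 0\le i\le k,\quad 0\le j<2^i,
\]
define a completion delivering every vertex of the walk. Let
$\psi(\rho)=\E\ln|B(w(\theta),\rho)|$, a nondecreasing function with values in
$[0,\ln n']$. At a fixed leaf position, the vertex $p$ and each walk vertex
being rounded are distributed as $w(\theta)$. Hence
\[
\E\,\ell_v\le O(\ln n)+3\sum_{i<k}\big(\psi(9M_i)-\psi(\rho_{i+1})\big)
\le O(\ln n)+3\lceil\log_218k\rceil\ln n'.
\]
The last sum telescopes because $9M_i/\rho_{i+1}=18k$. The completion has $M$
leaves of budget $1$, so some $\theta$ gives (B3).
\end{proof}

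\section{Quasi-Polynomial Runtime}

The function $G_y$ depends only on the marginal law of each reference
$\hat p_v$. This law is supported on values from $x^0$ and the earlier lists,
so we can maintain it explicitly. Lists of length $J=n^{O(\ln n)}t^4$ suffice.
The remaining obstacle is the number of constraints \eqref{eq:cover}. As
in~\cite{GL}, we use the rounding procedure to find violated ones.

Maintain the polytope $K$ obtained from $K_0$ by the constraints found so far,
and let $K_t$ now denote its value after step $t$. Before putting a point $y$
on the list, \emph{test} it as follows. For each $j<m$, perform $I$ independent
trials. A trial draws fresh $x^1,\dots,x^{t-1}$ from their lists, sets $x^t=y$,
forms $S$ from $j$ simulated runs, and draws $(R_v)$ as in
Lemma~\ref{lem:round}. It finds a \emph{violation} if the left side of
\eqref{eq:cover} is less than half the right side. In that case, add the
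constraint, project $y$ onto $K$, and test again.

After division by $f(N\mid S)$, a constraint has coefficients in $[0,2]$. Each
projection therefore lowers the squared distance to every point of the new $K$
by at least $1/(16|\cB|)$. After $O(|\cB|^2)$ projections, either $y$ passes or
$K$ is empty. The proof of Theorem~\ref{thm:ogd} uses only that projections do
not increase the distance to $x$, so it still applies to all $x\in K_t$. All
listed points lie in $K_{t-1}$. Thus the bound of Lemma~\ref{lem:frac} holds
conditionally on the randomness of the tests.

Put $\eta=1/(mn^2t^2)$ and $I=\Theta(\eta^{-1}\ln(ntJ|\cB|))$. Except with
probability $1/(n^2t^2)$, every listed point has violation probability at most
$\eta$ for every $j$. Assume this. Call the state $(x^1,\dots,x^t,S)$ after $j$
actual runs \emph{bad} if its conditional violation probability exceeds $1/2$.
Some bad state occurs with probability at most $2m\eta$. In any other state,
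the left side of \eqref{eq:cover} has expectation at least $f(N\mid S)/4$. By
Lemma~\ref{lem:round}, the next run then gains at least
$f(N\mid S)/(60(h+1))$ in expectation. So the request is still unsatisfied with
probability only $O(1/(n^2t^2))$. This completes the proof of
Theorem~\ref{thm:upper}.

\section{A $(\ln n)^{3-o(1)}$ lower bound on trees}\label{sec:tree}

The notation from here on is independent of the preceding sections. Let $L$ be
a large integer; our instances will have size $2^{O(L)}$. Put
\[
b=\lceil20\log_2L\rceil,\qquad \A=\F_2^b,\qquad q=|\A|\ge L^{20},\qquad B=L^4 .
\]

\begin{lemma}[Pairing Code]\label{lem:code}
There are finite sets $W,\Sigma$ with
$\ell:=\lceil\log_2|W\times\Sigma|\rceil=L^{o(1)}$, and an encoding
$C_\xi:W\to\Sigma$ of each $\xi\in\A^B$, with the following property. For each
$j\in[B]$ there are a partition of $W$ into ordered \emph{$j$-pairs} and a map
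$\phi_j:W\times\Sigma\to\A$ such that
\[
\phi_j(w^0,C_\xi(w^0))+\phi_j(w^1,C_\xi(w^1))=\xi_j
\]
for every $\xi$ and every $j$-pair $(w^0,w^1)$.
\end{lemma}

We say that $w^s$ is on \emph{side} $s$ of its pair. The proof is in
Appendix~\ref{app:code}.

\subsection{The Inner Tree.}

Set
\[
h=\lfloor L/\ell\rfloor=L^{1-o(1)},\qquad
\varepsilon=\frac{20\ln L}{h},\qquad
\Lambda=\Big\lfloor\frac{L}{100\,\varepsilon^2h}\Big\rfloor=L^{2-o(1)} .
\]
Note that $\Lambda\le L^2$. Let $\cT$ be the complete tree of height $h$ in
which the children of a node are indexed by $W\times\Sigma$. It has at most
$2^L$ leaves. A nonroot node $v$ costs $|W|^{-\dep(v)}/h$. Subtrees always
contain the root. The subtree $T_\xi$ that always takes the children
$(w,C_\xi(w))$, $w\in W$, costs $1$.

Fix $j\in[B]$ and $y\in\A$. The \emph{color} of a child $(w,c)$ on side $s$ is
$\phi_j(w,c)+sy$. Define a distribution $\mu_{j,y}$ on groups as follows. Each
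internal node independently picks a uniform $j$-pair and a uniform map
$\gamma:\A\to\{0,1\}$. It \emph{keeps} a child if the child lies on that pair
and its side equals $\gamma(\text{its color})$. A node \emph{survives} if it
and all its nonroot ancestors are kept. The group is the set of surviving
leaves.

If $\xi_j=y$, the two children of $T_\xi$ on a pair have the same color, so
exactly one is kept. Hence $T_\xi$ meets every group in the support of
$\mu_{j,\xi_j}$.

Fix a list $\cG_{j,y}$ of $8^L$ groups from the support with this property:
every set of leaves that a random group misses with probability at least
$e^{-L}$ is missed by some listed group. Independent samples work with positive
probability, since $2^{2^L}\exp(-8^Le^{-L})<1$.

\begin{lemma}\label{lem:step}
Fix $j$ and a subtree $T$ with $c(T)\le\Lambda$. For at least half of all
$y\in\A$, every subtree $T'$ meeting all groups of $\cG_{j,y}$ has
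$c(T'\setminus T)\ge1/20$.
\end{lemma}

\begin{proof}
A \emph{clash} is a node $v\in T$ together with a $j$-pair, on whose two sides
$v$ has children in $T$ of equal color. If $v$ has $n_0$ and $n_1$ children in
$T$ on these sides, a uniform $y$ creates a clash with probability at most
$\min\{1,n_0n_1/q\}\le(n_0+n_1)/(2\sqrt q)$. Let $X$ be the sum of
$2|W|^{-\dep(v)-1}$ over all clashes. Then
$\E X\le h\,c(T)/\sqrt q\le L^{-7}$, so $X\le1/10$ for at least half of all
$y$. Fix such a $y$, and suppose that $c(T'\setminus T)<1/20$. We show that
some listed group misses $T'$.

\emph{A biased distribution.} Modify $\mu=\mu_{j,y}$ to a law $\nu$ as follows.
Suppose that $v\in T$ picks a pair that is not a clash. Each color of a child
in $T$ on this pair then occurs in $T$ on one side $s$ only. Let $\gamma$ map
that color to $s$ with probability $(1-\varepsilon)/2$. All other choices are
unchanged, and the values of $\gamma$ remain independent given the pair.

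Under $\nu$, a child in $T$ is kept with probability at most $1/|W|$, and with
probability $(1-\varepsilon)/|W|$ if its pair is not a clash. On any path from
the root, the first node outside $T$ is kept with probability at most $2/|W|$,
and each later node with probability $1/|W|$.

\emph{A group from $\nu$ usually misses $T'$.} By averaging, there is a depth
$i\ge h/2$ at which $T'\setminus T$ has at most $|W|^i/10$ nodes. If a node of
$T'$ at depth $i$ survives, one of three events occurs.
\begin{itemize}
\item A node of $T'\setminus T$ at depth $i$ survives. This has probability at
most $2/10$.
\item A surviving node of $T$ picks a clash. This has probability at most
$X\le1/10$.
\item A node of $T$ at depth $i$ survives along a path without clashes. This
has probability at most $h\,c(T)(1-\varepsilon)^{h/2}\le L^{-7}$.
\end{itemize}
So the event $\mathcal E$ that the group misses $T'$ has
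$\nu(\mathcal E)\ge1/2$.

\emph{Changing back to $\mu$.} Reveal the choices of the surviving nodes only,
from the top down. Each biased bit contributes relative entropy at most
$\varepsilon^2$. A nonroot node $u\in T$ accounts for a biased bit only if its
parent survives and picks its pair, which has probability at most
$2|W|^{-\dep(u)}$. By the chain rule, the laws of the revealed choices satisfy
\[
\mathrm{KL}(\nu\,\|\,\mu)\le2\varepsilon^2h\,c(T)\le L/50 .
\]
Data processing gives
$\nu(\mathcal E)\ln(1/\mu(\mathcal E))\le\mathrm{KL}(\nu\,\|\,\mu)+\ln2$.
Therefore $\mu(\mathcal E)\ge e^{-L}$, and a listed group misses $T'$.
\end{proof}

\subsection{Repeating the Game.}

\begin{definition}[Outer Graph]
An \emph{outer graph with $P$ phases} is a rooted undirected graph with vertex
costs. It has distinguished vertices called \emph{ports}, a set $Y$ of
\emph{addresses}, and a partial map $\pi_{p,o}$ from ports to addresses for
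each $p\in[P]$ and $o\in\A$. We require:
\begin{itemize}
\item[(O1)] For each $a\in\A^P$, some connected set of cost at most $1$
contains the root and a set of $|Y|$ ports that every $\pi_{p,a_p}$ maps onto
$Y$.
\item[(O2)] Let $S$ be a connected set of cost at most $L^4$ containing the
root, and let $p\in[P]$. Each port in $S$ can be assigned a \emph{guess} in
$\A$ so that, for every $o$, the ports in $S$ whose guess is not $o$ are mapped
by $\pi_{p,o}$ to at most $|Y|/4$ addresses.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:compose}
Take an outer graph with $P\le L^2$ phases. Attach a copy of $\cT$ rooted at
each port, with costs divided by $|Y|$. Online group Steiner tree on this graph
has randomized competitive ratio $\Omega(P\Lambda)$, even with groups from a
fixed family of size $|Y|2^{O(L)}$.
\end{lemma}

\begin{proof}
Draw $a\in\A^P$ and $\xi\in\A^B$ uniformly. There are $P$ phases of $\Lambda$
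steps each, and every step has its own index $j\le P\Lambda\le B$. Step $j$ of
phase $p$ makes one request for each address $d$ and each $G\in\cG_{j,\xi_j}$.
The requested group is the union of the copies of $G$ below the ports in
$\pi_{p,a_p}^{-1}(d)$. The set in (O1), with $T_\xi$ below each of its $|Y|$
ports, shows that $\opt\le2$. By Yao's principle we may fix a deterministic
algorithm.

Condition on the history before phase $p$, and suppose that the current
solution $S$ costs at most $L^4$. Assign guesses by (O2). The symbol $a_p$ is
still uniform. So the nodes bought below ports that guess it correctly have
expected cost at most $L^4/q$, and cost at most $1/4$ with probability at least
$1/2$. Condition on such an $a_p$.

For an address $d$, superimpose the subtrees bought below the ports in
$\pi_{p,a_p}^{-1}(d)$ to get a subtree $T_d$ of $\cT$. At most $|Y|/4$
addresses receive a port of $S$ with a wrong guess. Over the other addresses,
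the unscaled costs $c(T_d)$ sum to at most $|Y|/4$. Hence at least half of all
addresses start the phase with $c(T_d)\le1$.

For each such address, $c(T_d)$ grows by at least $\Lambda/80$ in expectation
during the phase. This is clear if it ends above $\Lambda$ with probability at
least $1/2$. Otherwise, each step starts with $c(T_d)\le\Lambda$ with
probability at least $1/2$. Since $\xi_j$ is independent of the past,
Lemma~\ref{lem:step} then gives expected growth at least $1/80$ per step.

Different addresses use disjoint sets of ports, so the algorithm pays at least
the average growth over all addresses. The expected cost of the phase is thus
at least $\Lambda/320$, given $c(S)\le L^4$. Either the final cost exceeds
$L^4\ge P\Lambda$ with probability at least $1/2$, or every phase starts with
$c(S)\le L^4$ with probability at least $1/2$. In both cases the expected total
is at least $P\Lambda/640$.
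\end{proof}

For the bound on trees, let $P=\lfloor L/b\rfloor$. Take a star of cost zero
with a port for each $a\in\A^P$, and a single address. Define $\pi_{p,o}$
exactly on the ports with $a_p=o$. Then (O1) is clear, and (O2) holds with
port $a$ guessing $a_p$. The resulting graph is a tree, so the cost of a vertex
can be moved to the edge above it. There are $2^{O(L)}$ vertices and requests,
and the ratio is $\Omega(P\Lambda)=L^{3-o(1)}$. Taking $L$ to be a small
multiple of $\ln n$ and padding with unused vertices proves the first part of
Theorem~\ref{thm:lower}.

\section{A $(\ln n)^{4-o(1)}$ lower bound for vertex costs and directed graphs}
\label{sec:dir}

We now construct an outer graph of size $2^{O(L)}$ with $L^{2-o(1)}$ phases.

\subsection{Short Digests.}

Let $k=\lfloor L/b\rfloor$. A \emph{block} is a string $a\in\A^k$, which we pad
with zeros in order to encode it. A \emph{seed} is an array
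$\omega=(w_{t,t'})\in\Omega:=W^{b\times b}$. The \emph{digest} of $a$ with this
seed is
\[
\com(a,\omega)=\big(w_{t,t'},\,C_a(w_{t,t'})\big)_{t,t'\in[b]} .
\]
It has at most $b^2\ell=L^{o(1)}$ bits.

\begin{lemma}\label{lem:open}
For each $j\in[k]$ and $o\in\A$ there is a map $\open_{j,o}$ from digests to
$\Omega$ with the following property. For every block $a$, the map
$\omega\mapsto\open_{j,o}(\com(a,\omega))$ is a bijection if $a_j=o$, and has
image of size at most $|\Omega|/q$ otherwise.
\end{lemma}

\begin{proof}
Work entry by entry. Let $(w,c)$ be an entry in row $t$, with $w$ on side $s$
of its $j$-pair. Send it to the member of that pair on side
$\phi_j(w,c)_t+s(1+o_t)\in\F_2$. When $c=C_a(w)$, the output sides for the two
members of a pair sum to $(a_j)_t+1+o_t$. So the map on this entry permutes $W$
if $(a_j)_t=o_t$, and is two-to-one otherwise. If $a_j\neq o$, it is two-to-one
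on all $b$ entries of some row.
\end{proof}

\subsection{The Outer Graph.}

Let $g=\lfloor L/(b^2\ell)\rfloor$. A \emph{state} is a sequence of at most $g$
digests. States are vertices of cost zero. The empty state is the root, and the
states of length $g$ are the ports. For each state $\sigma$ of length $i-1<g$
and each block $a$, add a \emph{hub} $(\sigma,a)$ of cost
$|\Omega|^{-(i-1)}/g$. Join it to $\sigma$, and to the extension of $\sigma$ by
$\com(a,\omega)$ for every $\omega\in\Omega$. This graph has $2^{O(L)}$
vertices.

The phases are the pairs $(i,j)\in[g]\times[k]$, so $P=gk=L^{2-o(1)}\le L^2$.
Let $Y=\Omega^g$. The map $\pi_{(i,j),o}$ applies $\open_{j,o}$ to the $i$th
digest of a port, and replaces every other digest by its seed.

\begin{lemma}
This graph satisfies (O1) and (O2).
\end{lemma}

\begin{proof}
For (O1), split the given string into blocks $a^1,\dots,a^g$. Starting at the
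root, take the hub $(\sigma,a^i)$ and all its neighbors at each state $\sigma$
of length $i-1$ that has been reached. Each level costs $1/g$. We reach one
port for each sequence of seeds. By Lemma~\ref{lem:open}, every
$\pi_{(i,j),a^i_j}$ maps these ports bijectively to $Y$.

For (O2), fix $S$ and a phase $(i,j)$. A nonempty state separates its hubs and
extensions from the root. Hence, for each port in $S$, the set $S$ contains a
hub $(\sigma,a)$ joining the port's prefixes of lengths $i-1$ and $i$. Assign
the port to one such hub, and let its guess be $a_j$.

Consider a hub with $a_j\ne o$. The addresses of its ports agree in their first
$i-1$ coordinates. By Lemma~\ref{lem:open}, they take at most $|\Omega|/q$
values in coordinate $i$. Their number is therefore at most
\[
\frac{|\Omega|^{g-i+1}}{q}=\frac{g\,|Y|}{q}\cdot c(\sigma,a).
\]
Summing over the hubs in $S$ gives at most $g|Y|L^4/q\le|Y|/4$ addresses.
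\end{proof}

Lemma~\ref{lem:compose} now gives ratio $\Omega(P\Lambda)=L^{4-o(1)}$ for group
Steiner tree with vertex costs, using $2^{O(L)}$ vertices and requests.

For directed Steiner tree, orient all edges away from the root and give each
arc the cost of its head. For each of the $2^{O(L)}$ possible groups, add a
terminal with free arcs from the members of the group. The optimum is still at
most $2$. In any solution, the nonterminal vertices reachable from the root
form a connected set of no greater cost that meets all requested groups. So the
same lower bound holds. This completes the proofs of Theorems~\ref{thm:lower}
and~\ref{thm:main}.

\appendix
\section{The Pairing Code}\label{app:code}

We prove Lemma~\ref{lem:code}. It suffices to encode $\xi\in\F_2^B$. For
symbols in $\A$, concatenate the $b$ binary encodings at each position.

Let $K=\lceil\log_2B\rceil$. Let $A_2$ and $A_3$ be the least powers of $2$ and
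$3$ that exceed $\sqrt K$, and put $k=A_2A_3-1\in[K,6K]$. Since
$\binom{2k}{k}\ge B$, we can choose distinct $k$-subsets $S_1,\dots,S_B$ of
$[2k]$. Let $u_j\in\F_2^D$ be the indicator vector of the $(A_2-1)$-subsets of
$S_j$, and let $v_j\in\F_3^D$ be that of its $(A_3-1)$-subsets. We pad both to
a common dimension $D\le(2k)^{3\sqrt K}=L^{o(1)}$.

By Lucas' theorem, for $p\in\{2,3\}$ the coefficient $\binom{z}{A_p-1}$ is $1$
modulo $p$ if $A_p$ divides $z+1$, and is $0$ otherwise. Apply this with
$z=|S_i\cap S_j|$, noting that $z+1\le A_2A_3$ with equality only for $i=j$. We
get $\langle u_j,u_j\rangle=1$ and $\langle v_j,v_j\rangle=1$. For $i\ne j$, at
least one of $\langle u_i,u_j\rangle$ and $\langle v_i,v_j\rangle$ vanishes.

Let $\zeta\in\F_4$ have order $3$. For $w\in\F_3^D$ define
$F_\xi(w)=\sum_i\xi_i\,\zeta^{\langle w,v_i\rangle}u_i\in\F_4^D$. Then
\[
\big\langle u_j,\ F_\xi(w)+F_\xi(w+v_j)\big\rangle
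=\sum_i\xi_i\,\zeta^{\langle w,v_i\rangle}
 \big(1+\zeta^{\langle v_j,v_i\rangle}\big)\langle u_j,u_i\rangle
=\xi_j\,\delta_j(w),
\]
where $\delta_j(w)=\zeta^{\langle w,v_j\rangle}(1+\zeta)\ne0$.

Take $W=\F_3^D\times\{0,1\}$, $\Sigma=\F_4^D$ and $C_\xi(w,s)=F_\xi(w)$. The
$j$-pairs are $\big((w,0),(w+v_j,1)\big)$. Fix an $\F_2$-linear map
$\tau:\F_4\to\F_2$ with $\tau(1)=1$. At both positions of this pair, let
$\phi_j$ send the label $c$ to $\tau\big(\langle u_j,c\rangle/\delta_j(w)\big)$.
On a codeword the two values sum to $\xi_j$, as required. \qed

\end{document}
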